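\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\h{\mathfrak h}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\def\CC{\mathcal C}
\def\KK{\mathcal K}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Kolmogorov's theorem for the forced BO equation]{On Kolmogorov's theorem for the forced Benjamin--Ono equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that most solutions of the Benjamin--Ono equation with a small stationary forcing, given by an arbitrary trigonometric polynomial, are almost periodic in time and fill invariant tori of full dimension. Here ``most'' refers to a nondegenerate Gaussian measure in Birkhoff coordinates. The solutions need not be small, and apart from a Diophantine condition on their mean, no parameter is adjusted. To this end we show that the forcing is a local interaction along the chain of Birkhoff coordinates, and we prove Kolmogorov's theorem for this chain uniformly in its length.
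\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the forced Benjamin--Ono (BO) equation
\begin{equation}\label{fBO}
\partial_t u=\partial_x\big(|D|u-u^2+\e V(x)\big),\qquad x\in\T:=\R/2\pi\Z,\quad t\in\R,
\end{equation}
where $u$ is real valued, $D=-i\partial_x$, and $V$ is a real trigonometric polynomial. Forced versions of the BO equation describe internal waves generated by topography, see e.g.\ \cite{PS}. The mean $c$ of a solution is conserved, and smooth solutions are determined by their initial data, by the usual $L^2$ estimate for the difference of two solutions.

For $\e=0$ the equation is integrable. G\'erard\&Kappeler \cite{GK} constructed a nonlinear Fourier transform $\Phi:v\mapsto(\zeta_n(v))_{n\ge1}$, the Birkhoff map, which they studied further with Topalov \cite{GKT1}--\cite{GKT4}. Let $H^s_{r,0}$ be the Sobolev space of real functions on $\T$ of mean zero, $\h^s$ the space of sequences with $\sum n^{2s}|\zeta_n|^2<\infty$, and $I_n:=|\zeta_n|^2$. We use the following results.
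\begin{itemize}
\item[(B1)] For any $s\ge0$, $\Phi:H^s_{r,0}\to\h^{s+1/2}$ is a real analytic diffeomorphism \cite{GKT3}, \cite{GKT4}.
\item[(B2)] $\Phi$ is canonical: it transforms $\partial_tv=\partial_x\nabla F(v)$ into $\dot\zeta_n=i\partial_{\bar\zeta_n}(F\circ\Phi^{-1})$, $n\ge1$ \cite{GK}.
\item[(B3)] One has $\la v|v\ra=2\sum nI_n$, and the BO Hamiltonian equals $\sum_n n^2I_n-\sum_n(\sum_{k\ge n}I_k)^2$ \cite{GK}.
\end{itemize}
Hence for solutions of mean $c$, equation \eqref{fBO} is the Hamiltonian system for $\zeta=\Phi(u-c)$ with Hamiltonian $H=H_0+\e P$, where
\begin{equation}\label{ham}
H_0=\sum_{n\ge1}(n^2-2cn)I_n-\sum_{n\ge1}\Big(\sum_{k\ge n}I_k\Big)^2,\qquad P=\la\Phi^{-1}(\zeta)\,|\,V\ra .
\end{equation}
For $\e=0$ every solution lies on a torus on which all $I_n$ are constant. For a typical solution all $I_n$ are positive, so that this torus has full dimension.

In finite dimension, Kolmogorov's theorem says that after a small perturbation most of the phase space of a nondegenerate integrable system is still filled with such tori \cite{Ar}. Whether this remains true for partial differential equations is a basic question of their perturbation theory. Let us recall what is known.

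Tori of \emph{finite} dimension persist in great generality, see Kuksin \cite{Ku}, Kappeler\&P\"oschel \cite{KP}, Berti\&Kappeler\&Montalto \cite{BKM}, and, for perturbed BO equations, Liu\&Yuan \cite{LY}. Tori of infinite dimension were obtained by P\"oschel \cite{Po2}, Bourgain \cite{Bo}, and Biasco\&Massetti\&Procesi \cite{BMP}, among others, for equations containing infinitely many \emph{external parameters}, which are chosen so as to avoid resonances. For a fixed equation, only the actions are available to move the frequencies, and they tend to zero rapidly. This difficulty was overcome by Bernier\&Gr\'ebert\&Robert \cite{BGR} for small solutions of nonlinear Schr\"odinger equations, and very recently by Huang \cite{Hu} for generalized BO equations near constant states. In both papers one frequency is added at a time, each new mode being chosen very small or very high in terms of the previous ones. For initial data which are typical for a given probability measure, the results known to us give stability over long but finite times, see \cite{BFG}, \cite{BG}.

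Our main goal is to prove Kolmogorov's theorem for \eqref{fBO}, including its conclusion on the measure of the set of tori.

\subsection{Almost periodicity of most solutions}
We call $c\in\R$ Diophantine of exponent $\tau\ge1$ if for some $c_0>0$
\begin{equation}\label{dio}
{\rm dist}(2cq,\Z)\ge c_0\,q^{-\tau},\qquad\forall\,q\ge1 .
\end{equation}
For any $\tau>1$, almost every $c$ has this property. Given $A>0$ and $0<\alpha<1$, set
$$
a_n:=A\,e^{-n^\alpha},\qquad n\ge1,
$$
and let $\P$ be the law of a sequence of independent, centered, rotation invariant complex Gaussian variables $\zeta_n$ with $\mathbb E|\zeta_n|^2=a_n^2$. Denote by $\rho_c$ the law of $c+\Phi^{-1}(\zeta)$. This measure is carried by smooth functions and charges every open ball of $c+H^s_{r,0}$, for every $s\ge0$. It is one of the invariant measures of the unforced equation introduced by Tzvetkov \cite{Tz}.

\begin{theorem}\label{main}
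Let $V$ be a real trigonometric polynomial, $c$ Diophantine of exponent $\tau$, $0<\alpha<1/(1+\tau)$, and $A>0$. For any $\eta>0$ there exists $\e_0>0$ so that for any $|\e|\le\e_0$ there is a Borel set $\mathcal E$ of initial data with
$$
\rho_c(\mathcal E)\ge1-\eta
$$
and the following property. For any $u_0\in\mathcal E$ there exist a sequence $\omega=(\omega_n)_{n\ge1}$ of rationally independent real numbers and an injective map $U:\T^\N\to C^\infty(\T,\R)$, continuous for the product topology, so that
\begin{itemize}
\item[(i)] $u_0\in U(\T^\N)$, and for any $\phi\in\T^\N$ the curve $t\mapsto U(\phi+t\omega)$ is a smooth global solution of \eqref{fBO} of mean $c$;
\item[(ii)] there are numbers $\xi_n>0$ with
$$
\big|\zeta_n(U(\phi)-c)-\sqrt{\xi_n}\,e^{i\phi_n}\big|\le\eta\,n\,a_n,\qquad\forall\,\phi\in\T^\N,\ \forall\,n\ge1 .
$$
\end{itemize}
In particular, the solution with initial data $u_0$ is almost periodic with values in every Sobolev space.
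\end{theorem}

\begin{remark}
Theorem \ref{main} differs from the results quoted above in the following ways: (i) it applies to a set of initial data of probability close to one, for a measure which is fixed in advance; (ii) the equation is fixed, since $V$ is arbitrary, no value of $\e$ is excluded, and \eqref{dio} does not involve $V$ or $\e$; (iii) all modes are excited, with comparable amplitudes for neighbouring modes; (iv) the solutions may be large, since $A$ is arbitrary. We do not know of an earlier result with properties (i) and (ii) for a perturbation of an integrable PDE.
\end{remark}

\begin{remark}
The theorem does not cover resonant means such as $c=0$, amplitudes $a_n$ of polynomial decay, or perturbations of the nonlinearity as in \cite{Hu}. Also, $\rho_c$ is Gaussian in Birkhoff coordinates rather than in Fourier coefficients.
\end{remark}

\subsection{Kolmogorov's theorem, uniformly in the dimension}
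Denote by $H_N=H_0+\e P_N$ the restriction of $H$ to the subspace $\C^N$ on which $\zeta_n=0$ for all $n>N$, and by $\P_N$ the marginal of $\P$ on $\C^N$. For $\xi\in(0,\infty)^N$ let $T_\xi$ be the torus $\{|\zeta_n|^2=\xi_n,\ n\le N\}$. Theorem \ref{main} is obtained by letting $N\to\infty$ in the following result.

\begin{theorem}\label{uniform}
Under the assumptions of Theorem \ref{main} there exists $0<\gamma<1$, and for any $\eta>0$ there exist $B\ge1$ and $\e_0>0$, so that the following holds for any $N\ge1$ and $|\e|\le\e_0$. There are a compact set $\Xi_N$ of vectors $\xi$ satisfying
\begin{equation}\label{box}
B^{-2}n^{-2}a_n^2\le\xi_n\le B^2n^\gamma a_n^2,\qquad1\le n\le N,
\end{equation}
and a continuous map $\Psi_N$ from $\mathcal T_N:=\bigcup_{\xi\in\Xi_N}T_\xi$ to $\C^N$ with these properties.
\begin{itemize}
\item[(K1)] $\P_N(\Psi_N(\mathcal T_N))\ge1-\eta$.
\item[(K2)] Let $\hat a_n:=Bn^\gamma a_n$ and $|\zeta|_*:=\sup_n|\zeta_n|/\hat a_n$. For this norm, $\Psi_N-{\rm Id}$ is bounded by $\eta/B$, and it is $\frac12$-Lipschitz on each torus $T_\xi$.
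\item[(K3)] For any $\xi\in\Xi_N$ there is $\omega\in\R^N$ so that $t\mapsto\Psi_N((e^{it\omega_n}\zeta_n)_n)$ is a trajectory of $H_N$ for every $\zeta\in T_\xi$. Moreover $|\omega_n-n^2|\le Cn$ and $|m\cdot\omega|\ge\Delta(m)$ for any $m\in\Z^N\setminus\{0\}$, where $C$ and $\Delta(m)>0$ do not depend on $N$ or $\xi$.
\end{itemize}
\end{theorem}

\subsection{Applications}
By (B1) and the Kronecker--Weyl theorem, Theorem \ref{main} has the following consequence.

\begin{corollary}
Let $u$ be the solution of \eqref{fBO} with initial data in $\mathcal E$. Then all Sobolev norms of $u(t)$ are bounded for $t\in\R$, and for any $n\ge1$ the oscillation of $|\zeta_n(u(t)-c)|$ on $\R$ is at most $2\eta na_n$. Furthermore, for any continuous function $F$ on a Sobolev space, the time average of $F(u(t))$ exists and equals $\int_{\T^\N}F(U(\phi))\,d\phi$.
\end{corollary}

\subsection{Comments}
(i) Our starting point is the result of G\'erard\&Kappeler\&Topalov \cite{GKT2} that $\Phi$ is approximated at high frequencies by Tao's gauge transform \cite{Tao}: $\zeta_n(v)$ is close to $-n^{-1/2}\la v\,e^{-i\partial_x^{-1}v}|e^{inx}\ra$. Because of the gauge factor, the forcing is not smoothing in Birkhoff coordinates. It contributes to $\dot\zeta_n$ the hopping term $-i\e\sum_q\widehat V(q)\zeta_{n-q}$, which has the same relative size at every $n$. This suggests viewing \eqref{ham} as an infinite chain. We show in Section \ref{forcing} that the interactions along this chain are summable. Therefore the corrections which the iteration makes to the Hessian of $H_0$ stay small as operators, uniformly in $N$.

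\smallskip\noindent
(ii) Since the nonlinear part of the frequencies is tiny for high modes, some divisors are as small as an action $I_n$. Thanks to \eqref{dio}, this only happens for monomials of degree at least six in the high modes, and these have size $I_n^3$. We turn this margin into a convergent iteration through the choice \eqref{radii} of the complex domains.

\smallskip\noindent
(iii) The iteration follows Arnold's scheme \cite{Ar}. Norms adapted to local interactions go back to Fr\"ohlich\&Spencer\&Wayne \cite{FSW} and P\"oschel \cite{Po1}. The counting of small divisors by means of subexponential amplitudes is in the spirit of Bourgain \cite{Bo}. The idea of paying for divisors of the size of an action by the degree of a monomial underlies the rational normal forms of \cite{BFG}, \cite{BG}.

\smallskip\noindent
(iv) For the Calogero--Sutherland system, of which the BO equation is a continuum limit, certain external fields made of the first two harmonics preserve integrability \cite{In}. We know of no such structure for a general $V$, and none is used.

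\subsection{Organization of the paper. Notations}
In Section \ref{forcing} we compute and estimate $P_N$. Section \ref{iteration} contains the iteration, from which we derive Theorems \ref{uniform} and \ref{main} in Section \ref{proofs}. Two estimates for the norms of Section \ref{forcing} are proved in Appendix \ref{app}.

We write $\la f|g\ra=\frac1{2\pi}\int_\T f\bar g\,dx$, $\widehat f(q)=\la f|e^{iqx}\ra$, and $\la j\ra=1+|j|$. For an integer vector $k$, $|k|$ is its $\ell^1$ norm and $|k|_\infty$ its $\ell^\infty$ norm. Throughout the paper we fix $\beta$ and $\gamma$ with
\begin{equation}\label{exponents}
\alpha(1+\tau)<\beta<1,\qquad\gamma:=(\beta-\alpha)/4 .
\end{equation}
Constants never depend on $N$.

\section{The forcing in Birkhoff coordinates}\label{forcing}

\subsection{Coordinates and norms}
On $\C^N$ write $\zeta_n=\sqrt{I_n}e^{i\phi_n}$ and introduce
$$
p_j:=\sum_{n>j}I_n,\qquad\theta_j:=\phi_{j+1}-\phi_j,\qquad0\le j<N,
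$$
with $\phi_0:=0$ and $p_N:=0$, so that $I_n=p_{n-1}-p_n$. These coordinates are canonical. The derivative of $G$ along the flow of $F$ is
$$
\ad_FG=\{F,G\}=\sum_j\partial_{p_j}F\,\partial_{\theta_j}G-\partial_{\theta_j}F\,\partial_{p_j}G,
$$
and
\begin{equation}\label{H0}
H_0=\sum_j\big((2j+1-2c)p_j-p_j^2\big).
\end{equation}
To $k=(k_j)_{0\le j<N}\in\Z^N$ we always associate the vector $m=(m_n)_{1\le n\le N}$, $m_n:=k_{n-1}-k_n$, where $k_N:=0$, and the monomial
$$
e_k:=\prod_{m_n>0}\zeta_n^{m_n}\prod_{m_n<0}\bar\zeta_n^{\,|m_n|}=e^{ik\cdot\theta}\prod_nI_n^{|m_n|/2}.
$$
Note that
\begin{equation}\label{moments}
k_j=\sum_{n>j}m_n,\qquad\sum_jk_j=\sum_nnm_n,\qquad\sum_j(2j+1)k_j=\sum_nn^2m_n .
\end{equation}
A \emph{run} of $k$ is a maximal interval $[j',j'']$ of consecutive indices in $\supp k$. It has at most $|k|$ elements, and $m_{j''+1}\ne0$. If $j'\ge1$, then also $m_{j'}\ne0$, and $\sum_{n=j'}^{j''+1}m_n=0$.

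Let $\CC$ be a compact set of real vectors $p$ with $I_n\ge0$ for all $n$. We call $r>0$, $s\ge0$, $R=(R_n)_n$ \emph{admissible} parameters if
\begin{equation}\label{admissible}
R_n^2\ge I_n+2r\quad\text{on }\CC,\qquad1\le n\le N,
\end{equation}
and we set $W(k):=e^{s|k|}\prod_nR_n^{|m_n|}$. A \emph{Hamiltonian over $\CC$} is a series $f=\sum_kf_k(p)e_k$ whose coefficients are holomorphic on the union of the polydiscs $|p-p^*|_\infty<r$, $p^*\in\CC$. It is real if $f_{-k}=\overline{f_k}$ for real $p$. Given $p^*\in\CC$, we expand in $y=p-p^*$,
$$
f=\sum_{\sigma=(k,l)}f_\sigma\,y^le_k,\qquad l\in\Z_{\ge0}^N .
$$
For $\sigma\ne0$ put $d_j(\sigma):=|k_j|+l_j$ and $d(\sigma):=\sum_jd_j(\sigma)$. If $j_-$ and $j_+$ are the least and the largest index with $d_j(\sigma)\ne0$, put $h(\sigma):=\la j_+\ra^\beta$ and $h^\flat(\sigma):=\la j_+-j_-\ra^\beta$. Define
\begin{equation}\label{norm}
\|f\|_{r,s,R}:=\sup_{p^*\in\CC}\ \max_j\ \sum_{\sigma\ne0}d_j(\sigma)\,h(\sigma)\,|f_\sigma|\,r^{|l|}\,W(k),
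\end{equation}
and define $\|f\|^\flat_{r,s,R}\le\|f\|_{r,s,R}$ in the same way with $h^\flat$ in place of $h$. Both quantities measure the interactions which involve one given site $j$, and both ignore additive constants. The first one requires in addition that the interactions decay along the chain. They decrease if $r$, $s$, $R$, or $\CC$ decrease.

\subsection{Locality of the forcing}
Let $q_0$ be the degree of $V$.

\begin{proposition}\label{local}
$P_N$ is a real Hamiltonian over any $\CC$. It only contains monomials $e_k$ with $0<|k|\le q_0$ for which all nonzero $k_j$ have the same sign. For any admissible parameters with $r\le1/8$, $s\le4$, and $\max R_n\le\bar R$, one has $\|P_N\|^\flat_{r,s,R}\le C(V,\beta,\bar R)$.
\end{proposition}

The proof uses the following facts from \cite[Sections 2--4]{GK}, see also \cite{GKT2}. Let $\Pi$ be the Szeg\H{o} projection and $S$ multiplication by $e^{ix}$ on the Hardy space. For $v\in H^0_{r,0}$, the Lax operator $f\mapsto Df-\Pi(vf)$ has an orthonormal basis of eigenfunctions $f_n$, $n\ge0$, with eigenvalues $\lambda_n=n-\sum_{k>n}I_k$. With $\zeta_0:=1$, they satisfy
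\begin{gather}
\la1|f_n\ra=\sqrt{\kappa_n}\,\zeta_n,\qquad\la f_{n+1}|Sf_n\ra=\sqrt{\mu_{n+1}},\label{gk1}\\
(\lambda_{n'}-\lambda_n-1)\la f_{n'}|Sf_n\ra=-\la f_{n'}|1\ra\la v|Sf_n\ra,\label{gk2}
\end{gather}
and $f_{n+1}=Sf_n$ if $I_{n+1}=0$. Here $\kappa_0=\prod_{i\ge1}\big(1-\frac{I_i}{\lambda_i-\lambda_0}\big)$, and for $n\ge1$
\begin{gather*}
\kappa_n=\frac1{\lambda_n-\lambda_0}\prod_{1\le i\ne n}\Big(1-\frac{I_i}{\lambda_i-\lambda_n}\Big),\\
\mu_n=\Big(1-\frac{I_n}{\lambda_n-\lambda_0}\Big)\prod_{1\le i\ne n}\Big(1-\frac{I_nI_i}{(\lambda_i-\lambda_n)(\lambda_{i-1}-\lambda_{n-1})}\Big).
\end{gather*}

\begin{proof}[Proof of Proposition \ref{local}]
Let $v=\Phi^{-1}(\zeta)$ with $\zeta\in\C^N$. Then $\lambda_j=j-p_j$ for $0\le j\le N$.

We first recall why $\widehat v(q)$ is a trace (cf.\ \cite[Section 7]{GK}). Since $f_{N+i}=S^if_N$, the function $f_N$ is inner, and its model space is spanned by $f_0,\dots,f_{N-1}$. So $f_N$ is a Blaschke product with $N$ zeros $z_1,\dots,z_N$. The function $Df_N/f_N-v-N$ is real. By the eigenvalue equation, its product with $f_N$ has only negative frequencies, hence so has the function itself, and it must vanish. As $Df_N/f_N$ is the sum of the Poisson kernels of the $z_i$, we obtain for $q\ge1$
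$$
\widehat v(q)=\sum_i\bar z_i^{\,q}={\rm tr}\,M^q,\qquad M:=\big(\la f_{n'}|Sf_n\ra\big)_{0\le n,n'<N},
$$
because $M$ is the matrix of $S^*$ on the model space.

Taking $n'=n+1$ in \eqref{gk2} gives $-\la v|Sf_n\ra=(\mu_{n+1}/\kappa_{n+1})^{1/2}\zeta_{n+1}$, first for $I_{n+1}\ne0$ and then by continuity. Hence $M_{nn'}=(\mu_{n+1}\kappa_{n'}/\kappa_{n+1})^{1/2}E_{nn'}$, where
$$
E_{n,n+1}:=1,\qquad E_{nn'}:=\frac{\zeta_{n+1}\bar\zeta_{n'}}{\lambda_{n'}-\lambda_n-1}\quad(n'\ne n+1).
$$
With $b_n:=(\mu_{n+1}\kappa_n/\kappa_{n+1})^{1/2}$ and $n_{q+1}:=n_1$ it follows that
\begin{equation}\label{cycles}
\widehat v(q)=\sum_{0\le n_1,\dots,n_q<N}\ \prod_{i=1}^qb_{n_i}E_{n_in_{i+1}} .
\end{equation}
Each summand has phase $\theta_{n_1}+\dots+\theta_{n_q}$. It is the product of the corresponding $e_k$, of the $b_{n_i}$, of reciprocals of denominators, and of at most $q$ actions $I_{n_i}$. Since $P_N$ is a linear combination of the $\widehat v(q)$, $1\le q\le q_0$, and their conjugates, the claim on $k$ follows.

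Inserting $I_i=\lambda_i-\lambda_{i-1}-1$ into the products above, one finds for $0\le n<N$
$$
\kappa_n=\frac{\prod_{i<N,\,i\ne n-1,n}|\lambda_i-\lambda_n+1|}{\prod_{i\le N,\,i\ne n}|\lambda_i-\lambda_n|},\qquad
\frac{\mu_{n+1}}{\kappa_{n+1}}=\frac{\prod_{i\le N,\,i\ne n,n+1}|\lambda_i-\lambda_n-1|}{\prod_{i<N,\,i\ne n}|\lambda_i-\lambda_n|},
$$
where $i\ge0$. Thus $b_n=\prod_{0\le i\le N,\,i\ne n}b_{ni}$, where, with $t=|\lambda_i-\lambda_n|\ge|i-n|$,
$$
b_{ni}^2=\begin{cases}
1-t^{-2}&\text{if }i<N,\ |i-n|\ge2,\\
(1+t)\,t^{-2}&\text{if }i<N,\ |i-n|=1,\\
1-t^{-1}&\text{if }i=N\ge n+2,\\
t^{-1}&\text{if }i=N=n+1 .
\end{cases}
$$
Each $b_{ni}$ extends holomorphically to the disc of radius $1/2$ around the value of $t$ at $p^*$. It is uniformly bounded there, and $b_{ni}-1=O(\la i-n\ra^{-2})$ for $i<N$. It depends only on $y_i$ and $y_n$, and only on $y_n$ if $i=N$.

For a power series $G=\sum G_ly^l$ let $|G|_n:=\sum_l|G_l|r^{|l|}\max_{j\in\supp l}\la j-n\ra^\beta$, the maximum being $1$ for $l=0$. Let $|G|_{n,j}$ be the same sum with an extra factor $l_j$. Then $|\cdot|_n$ is submultiplicative and $|\cdot|_{n,j}$ obeys the Leibniz inequality. Since $2r\le1/4$, Cauchy's estimate gives
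$$
|b_{ni}-1|_n+|b_{ni}|_{n,i}+|b_{ni}|_{n,n}\le C\la i-n\ra^{\beta-2},\qquad i<N,
$$
while $|b_{nN}|_n+|b_{nN}|_{n,n}\le C$. As $\beta<1$, we conclude that
$$
|b_n|_n\le C,\qquad|b_n|_{n,j}\le C\la j-n\ra^{\beta-2}.
$$
In the same way, for $n'\ne n+1$ the Taylor coefficients of $(\lambda_{n'}-\lambda_n-1)^{-1}$, weighted by $(1+|l|)r^{|l|}$, have sum at most $C\la n'-n\ra^{-1}$. The diameter of $\{n_1,\dots,n_q\}$ is at most $\sum_i|n_{i+1}-n_i|$. Hence the contribution of one summand of \eqref{cycles} to the $j$th sum defining $\|\cdot\|^\flat$ is at most
$$
C\Big(\sum_i\la j-n_i\ra^{\beta-2}\Big)\Big(\sum_i\la n_{i+1}-n_i\ra^\beta\Big)\prod_i\la n_{i+1}-n_i\ra^{-1}.
$$
Fix one of the indices $n_i$ and sum the last two factors over the others. For $q\ge2$ the result is at most $q$ times the value at $0$ of the convolution of $\la n\ra^{\beta-1}$ with $q-1$ copies of $\la n\ra^{-1}$. This value is finite by Young's inequality, since $\la n\ra^{-1}$ belongs to $\ell^t(\Z)$ for every $t>1$ and $\la n\ra^{\beta-1}$ does for large $t$. The remaining sum $\sum_{n}\la j-n\ra^{\beta-2}$ is bounded as well.
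\end{proof}

\section{The iteration}\label{iteration}

In this section $B\ge1$ is fixed and $\hat a_n=Bn^\gamma a_n$. Let $\CC_{-1}$ be the set of $p$ whose actions $\xi_n=I_n$ satisfy \eqref{box}. Constants may depend on $V,c,\alpha,\beta,A,B$. The number $r_0>0$ is chosen sufficiently small in terms of these, and $|\e|\le r_0^3$. For $\nu\ge0$ set
$$
r_{\nu+1}:=r_\nu^{1.01},\quad\delta_\nu:=\frac1{100(\nu+1)^2},\quad s_{\nu+1}:=s_\nu-\delta_\nu,\quad t_{\nu+1}:=t_\nu+\delta_\nu,
$$
with $s_0:=3$ and $t_0:=1.9$. Thus $s_\nu\ge2$ and $t_\nu\le1.92$. Choose $B_1$ so that $B_1e^{-1.92n^\alpha}\ge16\hat a_n^2$ for all $n$, and define
\begin{equation}\label{radii}
R_{\nu,n}^2:=\max\big\{B_1e^{-t_\nu n^\alpha},\ \ r_\nu^{2/3}e^{-n^\alpha/5},\ \ 8r_\nu\big\}.
\end{equation}
These radii decrease with $\nu$, they satisfy $R_{\nu,n}\ge4\hat a_n$, and $(r,s,R_\nu)$ is admissible on $\CC_{-1}$ for any $r\le2r_\nu$. We write $W_\nu$ and $\|\cdot\|_\nu$ for the weight and the norm with parameters $(r_\nu,s_\nu,R_\nu)$.

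At step $\nu$ we remove those monomials whose weight does not decrease fast enough by itself, namely those with $k$ in the symmetric set
\begin{equation}\label{treated}
\KK_\nu:=\big\{k\ne0\,:\,W_{\nu+1}(k)>(r_{\nu+1}/r_\nu)^2\,W_\nu(k)\big\}.
\end{equation}
The middle term in \eqref{radii} ensures that no $k\in\KK_\nu$ has six factors in modes whose actions are below $r_\nu^{0.8}$.

\begin{proposition}\label{kam}
There exist compact sets $\CC_{-1}\supset\CC_0\supset\CC_1\supset\cdots$ and real Hamiltonians $\chi_\nu$, $f_\nu$, $Z_\nu$ over $\CC_\nu$, $\nu\ge0$, with the following properties. $Z_\nu$ depends only on $p$, while $\chi_\nu$ and $f_\nu$ have no term with $k=0$. With $H^{(-1)}:=H_N$,
$$
H^{(\nu)}:=e^{\ad_{\chi_\nu}}H^{(\nu-1)}=H_0+Z_0+\dots+Z_\nu+f_\nu ,
$$
and
\begin{gather}
\|\chi_\nu\|_\nu\le r_\nu^{1.1},\qquad\|Z_\nu\|_\nu\le r_\nu^{2.1},\qquad\|f_\nu\|_\nu\le r_\nu^2\sum_{i\le\nu}r_i^{0.1}\le r_\nu^2,\label{bounds}\\
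\P_N\big(p\in\CC_{\nu-1}\setminus\CC_\nu\big)\le r_\nu^{0.01}.\label{loss}
\end{gather}
Furthermore, with $\Omega^{(\nu)}:=\nabla_p(H_0+Z_0+\dots+Z_\nu)$,
\begin{equation}\label{nonres}
\CC_{\nu+1}=\big\{p\in\CC_\nu\,:\,|k\cdot\Omega^{(\nu)}(p)|\ge r_\nu^{5/6}\ \ \forall\,k\in\KK_\nu\big\}.
\end{equation}
\end{proposition}

The main point is the estimate \eqref{loss}, which rests on the next two lemmas.

\begin{lemma}\label{slice}
Let $X\subset\R^N$ be a Borel set which meets every line parallel to the $j$th axis in a set of length at most $t$. Then $\P_N(p\in X)\le t/a_{j+1}^2$.
\end{lemma}

\begin{proof}
The actions $I_n$ are independent exponential variables with means $a_n^2$. For $j=0$, only $I_1$ varies along such a line, and its density is at most $a_1^{-2}$. For $j\ge1$, only $I_j$ and $I_{j+1}$ vary, and their sum $\Sigma$ is constant. Their joint density is at most $a_j^{-2}a_{j+1}^{-2}e^{-\Sigma/a_j^2}$. Integrating first along the line and then in $\Sigma$ gives the claim.
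\end{proof}

\begin{lemma}\label{divisors}
Assume that $Z_0,\dots,Z_\nu$ are real Hamiltonians over $\CC_\nu\subset\CC_{-1}$ which depend only on $p$ and satisfy $\|Z_i\|_i\le r_i^{2.1}$. Define $\CC_{\nu+1}$ by \eqref{nonres}. Then
$$
\P_N(p\in\CC_\nu\setminus\CC_{\nu+1})\le r_\nu^{0.02}.
$$
Moreover, any $k\in\KK_\nu$ satisfies $|k|\le K:=\Lambda/(50\delta_\nu)$, where $\Lambda:=\log(1/r_\nu)$.
\end{lemma}

\begin{proof}
Write $r=r_\nu$, $\delta=\delta_\nu$, $\Omega=\Omega^{(\nu)}$, and $\ell:=\log(r_\nu/r_{\nu+1})=\Lambda/100$. Since $\Lambda=1.01^\nu\log(1/r_0)$, we have
\begin{equation}\label{K}
\Lambda\le K=2\ell/\delta\le C\Lambda(\log\Lambda)^2 .
\end{equation}
The terms of \eqref{norm} which are linear in $y_j$ give $|\partial_{p_j}Z_i|\le r_i^{1.1}\la j\ra^{-\beta}$ on $\CC_\nu$. By \eqref{H0} and \eqref{box} it follows that
\begin{equation}\label{freq}
|\Omega_j-(2j+1-2c)|\le C\la j\ra^{-\beta}\quad\text{on }\CC_\nu .
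\end{equation}

\smallskip
\emph{Step 1: the structure of $\KK_\nu$.}
Say that $n$ is of type 1, 2, or 3 if the maximum defining $R_{\nu+1,n}$ is attained by its first, second, or third term; in case of a tie take the last one. For these three types, $R_{\nu+1,n}/R_{\nu,n}$ is at most $e^{-\delta n^\alpha/2}$, $e^{-\ell/3}$, and $e^{-\ell/2}$, respectively. Hence any $k\in\KK_\nu$ satisfies
$$
\delta|k|+\frac\delta2\sum_{\text{type 1}}|m_n|n^\alpha+\frac\ell3\sum_{\text{type 2}}|m_n|+\frac\ell2\sum_{\text{type 3}}|m_n|<2\ell .
$$
This gives $|k|\le K$ and
\begin{equation}\label{structure}
\sum_{\text{type 1}}|m_n|n^\alpha\le2K,\qquad\sum_{\text{types 2, 3}}|m_n|\le5,\qquad\sum_{\text{type 3}}|m_n|\le3 .
\end{equation}
If $n$ is of type 1, then $B_1e^{-1.7n^\alpha}\ge r_{\nu+1}^{2/3}$. As $1.01\cdot\frac23\cdot\frac2{1.7}<0.8$, we infer that
\begin{equation}\label{type1}
a_n^2\ge r^{0.8}\quad\text{for $n$ of type 1.}
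\end{equation}
On the other hand, every $n\ge n_*:=(2\Lambda)^{1/\alpha}$ is of type 3.

\smallskip
\emph{Step 2: only few $k$ matter.}
Let $k\in\KK_\nu$, and suppose that $\supp k$ contains an index $J\ge J_*:=4K(n_*+K)$. A run containing an index $\ge n_*+K$ lies beyond $n_*$. It contributes a positive even number to the last sum in \eqref{structure}. So there is only one such run, it contains $J$, and on it $k_j$ is constant, equal to $1$ or $-1$. By \eqref{freq},
$$
|k\cdot\Omega|\ge2J-C-K\big(2(n_*+K)+C\big)\ge1\quad\text{on }\CC_\nu .
$$
Such $k$ therefore impose no condition in \eqref{nonres}.

We count the remaining $k$, which are supported in $[0,J_*)$, by counting the vectors $m$. By \eqref{structure}, there are at most $(2J_*+3)^5$ possibilities for the entries of types 2 and 3. For any $t>0$, the number of possibilities for the entries of type 1 is at most
$$
e^{2Kt}\prod_{n\ge1}\coth(tn^\alpha/2)\le\exp\big(2Kt+Ct^{-1/\alpha}\big),
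$$
as one sees by comparing $\sum_n\log\coth(tn^\alpha/2)$ with an integral. Take $t=K^{-\alpha/(1+\alpha)}$. By \eqref{K}, the number of remaining $k$ is at most
\begin{equation}\label{count}
(2J_*+3)^5\exp\big(CK^{1/(1+\alpha)}\big)\le r^{-0.001}.
\end{equation}
For each of them let $j_1$ be the least index with $|k_{j_1}|\ge|k|_\infty/6$.

\smallskip
\emph{Step 3: the case $a_{j_1+1}^2<r^{0.81}$.}
In this case $j_1\ge\Lambda^{1/\alpha}/C$ and $a_{j_1}^2<r^{0.8}$. By \eqref{type1}, no $n\ge j_1$ is of type 1, so that $\sum_{n\ge j_1}|m_n|\le5$. The maximum of $|k_j|$ is attained at some $j\ge j_1$, and \eqref{moments} yields $|k|_\infty\le5$. Hence $j_1=\min\supp k$, the vector $m$ is supported in $n\ge j_1$, and $\sum m_n=k_0=0$. Thus $|m|$ equals $2$ or $4$. By \eqref{moments} and \eqref{freq},
$$
\Big|k\cdot\Omega-\sum n^2m_n+2c\sum nm_n\Big|\le CK\Lambda^{-\beta/\alpha}.
$$
The right hand side is $o(K^{-\tau})$ as $r_0\to0$, by \eqref{exponents} and \eqref{K}.

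If $\sum nm_n=\sum k_j\ne0$, then \eqref{dio} gives $|k\cdot\Omega|\ge\frac12c_0K^{-\tau}\ge r^{5/6}$. If $\sum nm_n=0$, then $|m|=4$ and $\sum n^2m_n\ne0$, because a pair of integers is determined by its sum and the sum of its squares. Then $|k\cdot\Omega|\ge1/2$. So again $k$ imposes no condition.

\smallskip
\emph{Step 4: the case $a_{j_1+1}^2\ge r^{0.81}$.}
Let $p,p'\in\CC_\nu$ differ only in the coordinate $j_1$, by an amount $t\le K^{-20}$. We claim that
\begin{equation}\label{twist}
|k\cdot(\Omega(p)-\Omega(p'))|\ge t .
\end{equation}
The contribution of $H_0$ has modulus $2|k_{j_1}|t$. Consider $Z_i$ with $i\le\nu$.

If $t\le r_i/2$, we expand $Z_i$ at $p$. Only monomials $y^l$ with $l_{j_1}\ge1$ and $|l|\ge2$ contribute to the difference of the gradients, and $|l|t^{|l|-1}\le2t\,r_i^{|l|-2}$. Therefore
$$
\sum_j|\partial_{p_j}Z_i(p')-\partial_{p_j}Z_i(p)|\le2t\,r_i^{-2}\|Z_i\|_i\le2r_i^{0.1}t .
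$$
As $|k|_\infty\le6|k_{j_1}|$, the contribution of $Z_i$ is at most $12r_i^{0.1}|k_{j_1}|t$.

If $t>r_i/2$, then $r_i<2K^{-20}$. The contribution of $Z_i$ is then at most $2Kr_i^{1.1}\le4Kr_i^{0.1}t\le8r_i^{0.05}t$.

Summing over $i$ proves \eqref{twist} for $r_0$ small. On $\CC_{-1}$ the coordinate $p_{j_1}$ ranges in a bounded interval, which we cut into $CK^{20}$ pieces of length at most $K^{-20}$. By \eqref{twist}, the set $\{p\in\CC_\nu:|k\cdot\Omega(p)|<r^{5/6}\}$ meets each line parallel to the axis $j_1$ in a set of length at most $CK^{20}r^{5/6}$. By Lemma \ref{slice}, its probability is at most $CK^{20}r^{5/6-0.81}$. Since $5/6-0.81>0.023$, the lemma follows from \eqref{count}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kam}]
\emph{The initial step.} Here the whole of $\e P_N$ is removed, which produces the decay along the chain required by \eqref{norm}. Let $\CC_0$ be the set of $p\in\CC_{-1}$ with $|k\cdot\nabla H_0(p)|\ge r_0^{5/6}$ for all $k$ with nonnegative entries and $0<|k|\le q_0$. For these $k$ one has $k\cdot\nabla H_0\ge2\max\supp k-C$ on $\CC_{-1}$. So only a bounded number of them, with bounded supports, impose a condition, and
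$$
|k\cdot\nabla H_0|\ge\Delta_k:=C^{-1}r_0^{5/6}\la\max\supp k\ra\quad\text{on }\CC_0 .
$$
By \eqref{H0} and Lemma \ref{slice}, $\P_N(p\in\CC_{-1}\setminus\CC_0)\le Cr_0^{5/6}$, which gives \eqref{loss} for $\nu=0$.

For $k\ne0$ one has $h(\sigma)\le\la\max\supp k\ra^\beta h^\flat(\sigma)$. We apply Lemma \ref{division} with $Z=0$ and parameters $(2r_0,4,R_0)$. By Proposition \ref{local}, it provides $\chi_0$ with
$$
\{\chi_0,H_0\}=-\e P_N,\qquad\|\chi_0\|_{2r_0,4,R_0}\le C|\e|r_0^{-5/6}\le r_0^2 .
$$
Then $e^{\ad_{\chi_0}}H_N=H_0+g_0$ with $g_0=\sum_{i\ge1}\frac i{(i+1)!}\ad_{\chi_0}^i(\e P_N)$. By \eqref{lie} with $\delta=\log2$,
$$
\|g_0\|_0\le Cr_0^{-1}\,r_0^2\,|\e|\le r_0^{2.1}.
$$
Let $Z_0$ be the term of $g_0$ with $k=0$, and $f_0:=g_0-Z_0$.

\smallskip
\emph{The step from $\nu$ to $\nu+1$.} Define $\CC_{\nu+1}$ by \eqref{nonres}. Lemma \ref{divisors} gives \eqref{loss}, as $r_\nu^{0.02}\le r_{\nu+1}^{0.01}$. Let $\tilde f$ be the part of $f_\nu$ with $k\in\KK_\nu$, let $Z:=Z_0+\dots+Z_\nu$, and put $r':=e^{\delta_\nu}r_{\nu+1}\le2r_{\nu+1}$.

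We apply Lemma \ref{division} with parameters $(r',s_\nu,R_{\nu+1})$ and $\Delta_k=r_\nu^{5/6}$. One has $r_\nu^{5/6}\ge12Kr'$ by \eqref{K}. Assumption \eqref{hess} holds because $|l|(r'/r_i)^{|l|}\le2(r'/r_i)^2$ for $|l|\ge2$ and $i\le\nu$, and $2\sum_ir_i^{0.1}\le1$. We obtain $\chi=\chi_{\nu+1}$ with
$$
\{\chi,H_0+Z\}=-\tilde f,\qquad\|\chi\|_{r',s_\nu,R_{\nu+1}}\le2r_\nu^{7/6}\le r_{\nu+1}^{1.1}.
$$
Consequently,
$$
e^{\ad_\chi}H^{(\nu)}=H_0+Z+(f_\nu-\tilde f)+g,\qquad g:=\sum_{i\ge1}\frac1{i!}\ad_\chi^i\Big(f_\nu-\frac{\tilde f}{i+1}\Big).
$$
By \eqref{lie} with $\delta=\delta_\nu$, and since $19/6>3.1\cdot1.01$,
$$
\|g\|_{\nu+1}\le\frac C{\delta_\nu r_{\nu+1}}\,r_\nu^{7/6}\,r_\nu^2\le r_{\nu+1}^{2.1}.
$$
By the definition \eqref{treated} of $\KK_\nu$,
$$
\|f_\nu-\tilde f\|_{\nu+1}\le(r_{\nu+1}/r_\nu)^2\|f_\nu\|_\nu .
$$
Let $Z_{\nu+1}$ be the term of $g$ with $k=0$, and $f_{\nu+1}:=f_\nu-\tilde f+g-Z_{\nu+1}$. Then \eqref{bounds} holds at step $\nu+1$.
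\end{proof}

\section{Proofs of Theorem \ref{uniform} and Theorem \ref{main}}\label{proofs}

The radii $R_{\nu,n}$ of the high modes are much larger than their actual amplitudes $a_n$. To compare measures, we need to know that the transformations of Section \ref{iteration} are small on the scale of $a_n$. This is where the runs of $k$ are used a second time.

It is convenient to regard $\zeta$, $\bar\zeta$, and $p$ as independent complex variables. For $x=(\zeta,\bar\zeta,p)$ let
$$
|x|_\nu:=\max\{|\zeta|_*,\ |\bar\zeta|_*,\ |p|_\infty/r_\nu\},
$$
so that $|x|_\nu\le|x|_{\nu+1}$. For $p^*\in\CC_\nu$, let $\mathcal D_\nu(a,b)$ be the polydisc on which $|\zeta|_*,|\bar\zeta|_*\le a$ and $|p-p^*|_\infty\le br_\nu$. To a Hamiltonian $g$ we associate the holomorphic vector field $X_g$ given by
\begin{gather*}
\dot\zeta_n=i\partial_{\bar\zeta_n}g+i\zeta_n\sum_{j<n}\partial_{p_j}g,\qquad\dot{\bar\zeta}_n=-i\partial_{\zeta_n}g-i\bar\zeta_n\sum_{j<n}\partial_{p_j}g,\\
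\dot p_j=-i\sum_kk_jg_ke_k .
\end{gather*}
It preserves the relations $p_j=\sum_{n>j}\zeta_n\bar\zeta_n$, and on the set where they hold it is the Hamiltonian vector field of $g$. We identify $\C^N$ with the real points of this set. The density of $\P_N$ is a constant multiple of $e^{-Q}$, where, with $a_0^{-2}:=0$,
$$
Q:=\sum_nI_na_n^{-2}=\sum_j(a_{j+1}^{-2}-a_j^{-2})\,p_j .
$$

\begin{lemma}\label{fields}
Let $g$ be a Hamiltonian over $\CC_\nu$ with no term with $k=0$. Then on $\mathcal D_\nu(4,1/2)$,
$$
|X_g|_\nu\le r_\nu^{-1.05}\|g\|_\nu,\qquad|X_gQ|\le r_\nu^{-1.05}\|g\|_\nu .
$$
\end{lemma}

\begin{proof}
Write $r=r_\nu$ and $w(k):=\prod_n(4\hat a_n)^{|m_n|}$. We claim that
\begin{equation}\label{partner}
w(k)\le\min\{1,\ Cr^{-1}\hat a_{j+1}^2\}\,W_\nu(k)\qquad\text{if }k_j\ne0 .
\end{equation}
The bound $w(k)\le W_\nu(k)$ follows from $4\hat a_n\le R_{\nu,n}$. Let $[j',j'']$ be the run containing $j$, and note that $|\log(\hat a_{n+1}/\hat a_n)|\le1$. If $j'\ge1$, then $m_{j'}$ and $m_{j''+1}$ are nonzero. Since $R_{\nu,n}^2\ge8r$, we get
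$$
\frac{w(k)}{W_\nu(k)}\le e^{-2|k|}\,\frac{2\hat a_{j'}\hat a_{j''+1}}r\le\frac{2\hat a_{j+1}^2}r .
$$
If $j'=0$, then $j+1\le|k|$, and $w(k)/W_\nu(k)\le e^{-2|k|}\le C\hat a_{j+1}^2$. This proves \eqref{partner}.

It follows that the sums $S_j:=\sum_\sigma|k_j||g_\sigma|r^{|l|}w(k)$ satisfy
$$
S_j\le\min\{1,\ Cr^{-1}\hat a_{j+1}^2\}\,\la j\ra^{-\beta}\|g\|_\nu .
$$
On $\mathcal D_\nu(4,1/2)$ one has $|\dot p_j|\le S_j$. Since $|m_n|\le|k_{n-1}|+|k_n|$, with $S_N:=0$ one also has
$$
|\partial_{\zeta_n}g|,\ |\partial_{\bar\zeta_n}g|\le\frac{S_{n-1}+S_n}{4\hat a_n}\le Cr^{-1}\hat a_n\|g\|_\nu .
$$
As $|l|2^{1-|l|}\le1$ and all terms of $g$ have $k\ne0$,
$$
\sum_j|\partial_{p_j}g|\le r^{-1}\sum_jS_j\le Cr^{-1}\big(\log(1/r)\big)^{1/\alpha}\|g\|_\nu .
$$
These bounds give the first estimate. Finally, $|a_{j+1}^{-2}-a_j^{-2}|\le C\la j\ra^{\alpha-1}a_{j+1}^{-2}$, so that
$$
|X_gQ|\le Cr^{-1}\|g\|_\nu\sum_j\la j\ra^{\alpha-1-\beta+2\gamma}.
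$$
The last series converges by \eqref{exponents}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
We may assume that $\eta<1$. The probability that \eqref{box} fails for $\xi_n=I_n$ is at most $\sum_n(B^{-2}n^{-2}+e^{-B^2n^\gamma})$. Choose $B$ so that this is at most $\eta/3$. Then choose $r_0$ so small that Proposition \ref{kam} applies and
$$
\sum_\nu r_\nu^{0.01}\le\frac{\eta}{100B},
$$
and set $\e_0:=r_0^3$. Let $\Xi_N$ be the set of actions corresponding to $\CC_\infty:=\bigcap_\nu\CC_\nu$. By \eqref{loss}, $\P_N(\mathcal T_N)\ge1-\eta/2$.

Fix $p^*\in\CC_\infty$. By \eqref{bounds} and Lemma \ref{fields}, $|X_{\chi_\nu}|_\nu\le r_\nu^{0.05}$ on $\mathcal D_\nu(4,1/2)$. By Cauchy's estimate, the differential of $X_{\chi_\nu}$ has norm at most $4r_\nu^{0.05}$ on $\mathcal D_\nu(3,1/4)$. Hence the flow of $X_{\chi_\nu}$ starting in $\mathcal D_\nu(2,1/8)$ exists for complex times $|t|\le2$. Its time one map $\psi_\nu$ has the following properties on $\mathcal D_\nu(2,1/8)$:
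\begin{itemize}
\item for the norm $|\cdot|_\nu$, the map $\psi_\nu-{\rm Id}$ is bounded by $r_\nu^{0.05}$ and is $8r_\nu^{0.05}$-Lipschitz;
\item $|Q\circ\psi_\nu-Q|\le r_\nu^{0.05}$;
\item $H^{(\nu-1)}\circ\psi_\nu=H^{(\nu)}$ at the points of $\C^N$, by Taylor's formula in $t$.
\end{itemize}
Since the norms $|\cdot|_\nu$ increase with $\nu$, the map $\Psi^{(\nu)}:=\psi_0\circ\dots\circ\psi_\nu$ is defined on $\mathcal D_\nu(3/2,1/16)$ and is $2$-Lipschitz from $|\cdot|_\nu$ to $|\cdot|_0$. The same Lipschitz bound holds for $\psi_i\circ\dots\circ\psi_\nu$ from $|\cdot|_\nu$ to $|\cdot|_i$. The torus over $p^*$ lies in $\mathcal D_\nu(1,0)$ for every $\nu$. Therefore $\Psi^{(\nu)}$ converges uniformly on $\mathcal T_N$ to a continuous map $\Psi_N$.

\smallskip
\emph{(K2).} Write $\Psi^{(\nu)}-{\rm Id}=\sum_{i\le\nu}(\psi_i-{\rm Id})\circ\psi_{i+1}\circ\dots\circ\psi_\nu$. For two points of the same torus, the distance $|\cdot|_\nu$ equals $|\cdot|_*$. So on each torus $\Psi_N-{\rm Id}$ is bounded by $\sum r_i^{0.05}\le\eta/B$, and its Lipschitz constant is at most $16\sum r_i^{0.05}\le1/2$.

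\smallskip
\emph{(K1).} On a neighbourhood of $\mathcal T_N$ in $\C^N$, the map $\Psi^{(\nu)}$ is a composition of Hamiltonian flows. It is thus injective and volume preserving, and it changes $Q$ by at most $\eta/2$. Hence
$$
\P_N(\Psi^{(\nu)}(\mathcal T_N))\ge e^{-\eta/2}\,\P_N(\mathcal T_N)\ge1-\eta .
$$
Every neighbourhood of the compact set $\Psi_N(\mathcal T_N)$ contains $\Psi^{(\nu)}(\mathcal T_N)$ for large $\nu$, and (K1) follows.

\smallskip
\emph{(K3).} Since $|\nabla Z_i(p^*)|_\infty\le r_i^{1.1}$, the vectors $\Omega^{(\nu)}(p^*)$ converge to a limit $\Omega$. Set $\omega^{(\nu)}_n:=\sum_{j<n}\Omega_j^{(\nu)}(p^*)$ and $\omega_n:=\sum_{j<n}\Omega_j$. By \eqref{freq}, $|\omega_n-n^2|\le Cn$.

Let $\zeta$ belong to the torus over $p^*$. The curve $x_\nu(t):=(e^{it\omega^{(\nu)}_n}\zeta_n)_n$ is a trajectory of $H^{(\nu)}-f_\nu$, and $\Psi^{(\nu)}$ is canonical. Therefore
$$
\frac d{dt}\Psi^{(\nu)}(x_\nu)-X_{H_N}\big(\Psi^{(\nu)}(x_\nu)\big)=-d\Psi^{(\nu)}X_{f_\nu}(x_\nu).
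$$
By \eqref{bounds} and Lemma \ref{fields}, the right hand side is at most $2r_\nu^{0.95}$ in the norm $|\cdot|_0$. Letting $\nu\to\infty$ in the integrated equation shows that $t\mapsto\Psi_N((e^{it\omega_n}\zeta_n)_n)$ is a trajectory of $H_N$.

Finally let $m\ne0$, and let $k$ be given by \eqref{moments}, so that $m\cdot\omega=k\cdot\Omega$. As $\nu\to\infty$, $W_{\nu+1}(k)/W_\nu(k)\to1$. So there is an integer $\nu$, depending on $m$ but not on $N$ or $p^*$, with $k\in\KK_\nu$ and $|k|\sum_{i>\nu}r_i^{1.1}\le\frac12r_\nu^{5/6}$. By \eqref{nonres}, $|m\cdot\omega|\ge\frac12r_\nu^{5/6}=:\Delta(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E_N$ be the set of sequences whose first $N$ entries form a point of $\Psi_N(\mathcal T_N)$, and let $E$ be the set of sequences belonging to $E_N$ for infinitely many $N$. Then $E$ is a Borel set and $\P(E)\ge1-\eta$ by (K1). By \eqref{box} and (K2), every $\zeta\in E$ satisfies $|\zeta|_*\le2$. We set $\mathcal E:=c+\Phi^{-1}(E)$.

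Let $\zeta^0\in E$. For infinitely many $N$ there are $\xi^N\in\Xi_N$ and $\phi^N\in\T^\N$ so that $U_N(\phi^N)=(\zeta^0_n)_{n\le N}$. Here
$$
\iota_N(\phi):=\Big(\sqrt{\xi^N_n}\,e^{i\phi_n}\Big)_{n\le N},\qquad U_N:=\Psi_N\circ\iota_N ,
$$
and we extend finite sequences by zeros. Let $\omega^N$ be the frequency vector given by (K3). Passing to a subsequence, we may assume that $\xi^N\to\xi$, $\omega^N\to\omega$, and $\phi^N\to\phi^0$ coordinatewise. By \eqref{box}, all $\xi_n$ are positive. By (K3), the $\omega_n$ are rationally independent.

Since $\sqrt{\xi^N_n}\le n^{-\gamma/2}\hat a_n$, the maps $\iota_N$ are equicontinuous from $\T^\N$ to the norm $|\cdot|_*$, and they converge uniformly in this norm to the injective map $\iota(\phi):=(\sqrt{\xi_n}e^{i\phi_n})_n$. By (K2), the $U_N$ are equicontinuous as well. They take values in the set $\{|\zeta|_*\le2\}$, which is compact in every $\h^s$. By the Arzel\`a--Ascoli theorem, a subsequence converges, uniformly on $\T^\N$ and in every $\h^s$, to a continuous map $U_\infty$ with $U_\infty(\phi^0)=\zeta^0$. In the limit, (K2) gives
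$$
|U_\infty-\iota|_*\le\eta/B,\qquad|U_\infty(\phi)-U_\infty(\phi')|_*\ge\tfrac12|\iota(\phi)-\iota(\phi')|_* .
$$
So $U:=c+\Phi^{-1}\circ U_\infty$ is continuous and injective and satisfies (ii).

For $n\le N$, the curve $t\mapsto U_N(\phi+t\omega^N)$ satisfies $\dot\zeta_n=i\partial_{\bar\zeta_n}H(\zeta)$. By (B1), the right hand side is a continuous function on $\h^s$ for large $s$. Hence $\zeta(t):=U_\infty(\phi+t\omega)$ satisfies the same equation for every $n$. Put $v(t):=\Phi^{-1}(\zeta(t))$ and $Y(v):=\partial_x(|D|v-v^2-2cv+\e V)$. By (B2) and (B3), the equation reads $\dot\zeta=d\Phi(v)Y(v)$, and its right hand side is continuous in $t$ with values in every $\h^s$. By (B1) it follows that $\dot v=Y(v)$ in every Sobolev space. Thus $c+v$ is a smooth solution of \eqref{fBO}, which proves (i).
\end{proof}

\appendix
\section{Poisson brackets and division by small divisors}\label{app}

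In this appendix the parameters $(r,s,R)$ are admissible, and constants are absolute.

\begin{lemma}\label{bracket}
For any $0<\delta\le\min\{1,s\}$,
\begin{equation}\label{br}
\|\{f,g\}\|_{re^{-\delta},s-\delta,R}\le\frac C{\delta r}\,\|f\|_{r,s,R}\,\|g\|^\flat_{r,s,R}.
\end{equation}
Consequently, if $\|\chi\|_{r,s,R}\le\delta r/C'$ with $C'$ large enough, then
\begin{equation}\label{lie}
\sum_{i\ge1}\frac1{i!}\|\ad_\chi^ig\|_{re^{-\delta},s-\delta,R}\le\frac{C'}{\delta r}\,\|\chi\|_{r,s,R}\,\|g\|^\flat_{r,s,R}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $p^*$. Let $r'=re^{-\delta}$, and let $W'$ be the weight with parameters $(s-\delta,R)$. For $\sigma=(k,l)$ put $[\sigma]:=r^{|l|}W(k)$. Then $r'^{|l|}W'(k)=e^{-\delta d(\sigma)}[\sigma]$. The bracket of two monomials $\sigma=(k,l)$ and $\sigma'=(k',l')$ is
\begin{multline*}
\{y^le_k,y^{l'}e_{k'}\}\\
=i\,y^{l+l'}e_ke_{k'}\Big(\sum_j\frac{l_jk'_j-l'_jk_j}{y_j}+\sum_n\frac{|m_n|m'_n-|m'_n|m_n}{2I_n}\Big).
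\end{multline*}
Here $e_ke_{k'}=e_{k+k'}\prod_nI_n^{\varrho_n}$, where $|m_n+m_n'|+2\varrho_n=|m_n|+|m'_n|$. The $n$th term of the second sum vanishes unless $\varrho_n\ge1$, so the bracket is a polynomial in $y$ times $e_{k+k'}$.

By \eqref{admissible}, the coefficients of $I_n=I_n(p^*)+y_{n-1}-y_n$, weighted by $r'^{|l|}$, have absolute sum at most $R_n^2$. Moreover $R_n^{-2}\le1/r$. Hence the coefficients of the bracket, weighted by $r'^{|l''|}W'(k+k')$, have absolute sum at most
$$
\frac Cr\,\Gamma(\sigma,\sigma')\,e^{-\delta d(\sigma)-\delta d(\sigma')}[\sigma][\sigma'],\qquad\Gamma(\sigma,\sigma'):=\sum_{|i-i'|\le1}d_i(\sigma)d_{i'}(\sigma').
$$
Since $\varrho_n\le|k_{n-1}|+|k_n|$, every monomial $\sigma''=(k+k',l'')$ which occurs satisfies
$$
d_j(\sigma'')\le3\sum_{|i-j|\le1}\big(d_i(\sigma)+d_i(\sigma')\big).
$$
If $\Gamma(\sigma,\sigma')\ne0$, the supports of $\sigma$ and $\sigma'$ are at distance at most one, so that $h(\sigma'')\le Ch(\sigma)h^\flat(\sigma')$.

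We now sum over $\sigma$ and $\sigma'$. For the terms containing $d_i(\sigma)$ we first sum over $\sigma'$, using
$$
\sum_{\sigma'}\Gamma(\sigma,\sigma')\,h^\flat(\sigma')|g_{\sigma'}|[\sigma']\le3d(\sigma)\|g\|^\flat_{r,s,R}.
$$
Then we use $d(\sigma)e^{-\delta d(\sigma)}\le1/\delta$ and sum over $\sigma$. The terms containing $d_i(\sigma')$ are treated symmetrically. This proves \eqref{br}. The same computation bounds the constant term of $\{f,g\}$ by $N$ times the right hand side of \eqref{br}, so that constant terms cause no problem of convergence for fixed $N$.

Applying \eqref{br} $i$ times with $\delta/i$ in place of $\delta$, we bound $\|\ad_\chi^ig\|_{r',s-\delta,R}$ by $(Ci\|\chi\|_{r,s,R}/(\delta r))^i\|g\|^\flat_{r,s,R}$. Since $i^i\le e^ii!$, estimate \eqref{lie} follows.
\end{proof}

\begin{lemma}\label{division}
Let $Z$ be a real Hamiltonian over $\CC$ which depends only on $p$. Assume that at every $p^*\in\CC$ its Taylor coefficients $Z_l$ satisfy
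\begin{equation}\label{hess}
\sum_{|l|\ge2}l_j\,|l|\,h(0,l)\,|Z_l|\,r^{|l|}\le r^2,\qquad0\le j<N,
\end{equation}
and let $\Omega:=\nabla_p(H_0+Z)$. Let $g$ be a real Hamiltonian over $\CC$. Assume that every $k$ with $g_k\ne0$ satisfies $0<|k|\le K$ and $|k\cdot\Omega|\ge\Delta_k\ge12Kr$ on $\CC$. Then
$$
\chi:=\sum_k\frac{g_k}{i\,k\cdot\Omega}\,e_k
$$
is a real Hamiltonian over $\CC$, it solves $\{\chi,H_0+Z\}=-g$, and
$$
\|\chi\|_{r,s,R}\le2\,\Big\|\sum_k\Delta_k^{-1}g_ke_k\Big\|_{r,s,R}.
$$
\end{lemma}

\begin{proof}
Fix $p^*$, and denote by $\|\cdot\|$ the norm \eqref{norm} at this point alone. One has
$$
\Omega_i(p)-\Omega_i(p^*)=-2y_i+\sum_{|l|\ge2}l_iZ_l\,y^l/y_i .
$$
By \eqref{hess} this is at most $3r$ on the polydisc. So $k\cdot\Omega$ does not vanish there, and $\chi$ is well defined and solves the stated equation.

Let $F=\sum F_ke_k$ contain only vectors $k$ with $g_k\ne0$, and put
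$$
\mathcal MF:=\sum_kk\cdot(\Omega(p)-\Omega(p^*))\,F_ke_k .
$$
Multiplying a monomial $\sigma$ by $-2k_iy_i$ does not change $h(\sigma)$ and at most doubles $d_j(\sigma)$. These terms contribute at most $4Kr\|F\|$ to $\|\mathcal MF\|$.

Multiplying $\sigma$ by $k_il_iZ_ly^l/y_i$ gives a monomial with weight at most $h(\sigma)h(0,l)$ and $j$th degree at most $d_j(\sigma)+l_j$. For the part with $d_j(\sigma)$, we sum first over $l$, using \eqref{hess} at the site $i$, and then over $i$ and $\sigma$. This gives at most $Kr\|F\|$. For the part with $l_j$, we sum first over $\sigma$, using $|k_i|\le d_i(\sigma)$, and then over $i$ and $l$, using \eqref{hess} at the site $j$. This gives at most $r\|F\|$. Altogether $\|\mathcal MF\|\le6Kr\|F\|$.

Let $\mathcal N$ denote division of the $k$th coefficient by $k\cdot\Omega(p^*)$. Then $\|\mathcal N\mathcal MF\|\le\frac12\|F\|$, and $i\chi=\sum_{n\ge0}(-\mathcal N\mathcal M)^n\mathcal Ng$. The claimed estimate follows.
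\end{proof}

\end{document}
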